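\documentclass[12pt]{amsart}

\usepackage{amssymb,fullpage,euscript}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cl}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{df}{Definition}

\newcommand{\gt}{\mathfrak}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\be}{{\mathfrak b}}
\newcommand{\te}{{\mathfrak t}}
\newcommand{\el}{{\mathfrak l}}
\newcommand{\eus}{\EuScript}
\newcommand{\gA}{{\eus A}}
\newcommand{\gF}{{\eus F}}
\newcommand{\gS}{{\eus S}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\ap}{\alpha}
\newcommand{\lb}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{{\boldsymbol x}}
\newcommand{\bbk}{\Bbbk}
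\newcommand{\ad}{{\mathrm{ad\,}}}
\newcommand{\ind}{{\mathrm{ind\,}}}
\newcommand{\Ima}{{\mathrm{Im\,}}}
\newcommand{\Lie}{{\mathsf{Lie\,}}}
\newcommand{\rk}{{\mathsf{rk\,}}}
\newcommand{\trdeg}{{\mathsf{tr.deg\,}}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\setlength{\parskip}{3pt plus 2pt minus 0pt}

\title[Argument shift on arbitrary coadjoint orbits]
{Mishchenko--Fomenko subalgebras on arbitrary coadjoint orbits and the index of centralisers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{integrable systems, argument shift method, coadjoint orbits, Elashvili's conjecture}
\subjclass[2020]{17B63, 17B08, 17B20, 17B80}

\begin{abstract}
Let $\g$ be a reductive Lie algebra and $\gF_a\subset\gS(\g)$ the Mishchenko--Fomenko subalgebra with shift $a$. We compute the transcendence degree of the restriction of $\gF_a$ to $\co$ for every $a$ and every coadjoint orbit $\co$. If $a$ is regular, then $\gF_a$ is complete on every orbit, which answers a question of Panyushev and Yakimova; moreover, all its fibres in every orbit are Lagrangian. The method also gives a case-free proof of Elashvili's conjecture on the index of centralisers.
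\end{abstract}
\maketitle

\section*{Introduction}
\noindent
Coadjoint orbits are the symplectic leaves of the Lie--Poisson bracket. Hence a Poisson-commutative subalgebra $\gA$ of the symmetric algebra $\gS(\g)$ supplies commuting functions on all orbits at once. One says that $\gA$ is {\it complete\/} on an orbit $\co$ if these functions form an integrable system, that is, if $\trdeg(\gA|_\co)=\frac12\dim\co$. On a non-regular orbit, this is a delicate property, because the generators of $\gA$ acquire many relations there.

Throughout, $G$ is a connected reductive group over an algebraically closed field $\bbk$ of characteristic zero, and $\g=\Lie G$ is identified with $\g^*$. The {\it Mishchenko--Fomenko (=\,MF) subalgebra\/} $\gF_a$ with shift $a\in\g$ is generated by the functions $x\mapsto H(x+ta)$, where $H\in\gS(\g)^\g$ and $t\in\bbk$. It is Poisson-commutative, and for regular $a$ it is complete on generic orbits~\cite{mf}. Completeness on all regular orbits is due to Tarasov~\cite{ta} for regular semisimple $a$ and to Crooks, Rosemann, and R\"oser~\cite{crr} for any regular $a$. Panyushev and Yakimova proved that, for regular $a$, the algebra $\gF_a$ is complete on every orbit that is regular or closed \cite[Thm~2.4]{py}. Using Elashvili's conjecture, they also obtained completeness on all orbits for $a$ in an unspecified dense open set \cite[Prop.~2.8]{py}, and they raised the question whether every regular $a$ has this property.

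We show that the answer is affirmative, in a stronger form. For {\bf every} regular $a$ and {\bf every} orbit $\co$, the algebra $\gF_a$ is complete on $\co$ and {\bf all} its fibres in $\co$ are Lagrangian (Theorem~\ref{thm-reg}). This also extends Moreau's equidimensionality theorem~\cite{mo} from $\g$ to its irreducible closed $G$-stable subvarieties.

Next, we remove the hypothesis on $a$. By Theorem~\ref{thm-all},
\[
   \trdeg(\gF_a|_\co)=\frac12\Bigl(\dim\co+\dim Ga-\max_{x\in\co}\dim G(x+a)\Bigr)
\]
for any $a\in\g$ and any orbit $\co$. The algebra $\gF_a$ consists of $G^a$-invariants, and no Poisson-commutative subalgebra of $\bbk(\co)^{G^a}$ has a larger transcendence degree. If $\g$ is simple and $\co\ne\{0\}$, then $\gF_a$ is complete on $\co$ if and only if $a$ is regular (Corollary~\ref{cl-iff}).

{\it Elashvili's conjecture\/} is the equality $\ind\g^x=\rk\g$ for all $x\in\g$. Its relevance to the argument shift method is explained by Bolsinov's completeness criterion~\cite{bols}. The equality was established by Yakimova for the classical Lie algebras~\cite{ya} and by de Graaf, with a computer, for the exceptional ones~\cite{gr}. The almost general proof of Charbonnel and Moreau~\cite{cm10} still treats some rigid nilpotent orbits individually. We do not use these results. The conjecture comes out as a consequence of Theorem~\ref{thm-all}, see Corollary~\ref{cl-el}. To our knowledge, this is its first case-free proof.

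Our main tool is Theorem~\ref{thm-lin}: if $x$ and $a$ vary so that all invariants of $x+ta$ stay fixed, then the Kirillov--Kostant form of $x+ta$, evaluated on two such variations, is linear in $t$. In the proof, $x+ta$ is put into a Borel subalgebra, which is then extended to special values of $t$ using the projectivity of the flag variety. This device is borrowed from Ginzburg's proof that the global nilpotent cone is Lagrangian~\cite{gi}. It is natural here, since $\gF_a$ is known to be a Hitchin system on $\mathbb P^1$ with an irregular singularity~\cite{fft}. For related results on Higgs bundles with poles, see~\cite{bkv,ll}. No moduli spaces are needed below. The use of pencils of skew-symmetric forms in completeness questions goes back to~\cite{bols}.

In Section~\ref{sect:5}, we prove that the limits of MF-subalgebras in the sense of Vinberg and Shuvalov are complete on every orbit, again with Lagrangian fibres. The fibres of the Gelfand--Tsetlin subalgebras for $\gt{gl}_n$ and $\gt{so}_n$ are Lagrangian as well, which strengthens \cite[Thms~4.3 and~5.8]{py}. An example in type ${\sf G}_2$ shows that, for an arbitrary singular shift, the corresponding statement holds for generic fibres only.

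\section{Poisson-commutative subalgebras and their fibres}
\label{sect:1}

\noindent
Fix a non-degenerate invariant symmetric bilinear form $(\ ,\ )$ on $\g$. Then $\gS(\g)=\bbk[\g]$ and $\{F_1,F_2\}(x)=\hat x(\textsl{d}_xF_1,\textsl{d}_xF_2)$, where $\hat x(\xi,\eta)=(x,[\xi,\eta])$. The kernel of $\hat x$ is the centraliser $\g^x$. The {\it Kirillov--Kostant form\/} on $T_x(Gx)=[\g,x]=(\g^x)^\perp$ is given by
\[
    \omega_x([\xi,x],[\eta,x])=(x,[\xi,\eta]).
\]
Set $l=\rk\g$. An element $x$ is {\it regular\/} if $\dim\g^x=l$. For any Lie algebra $\gt q$, the number $\ind\gt q$ is the least dimension of the stabiliser of a linear form on $\gt q$.

Let $B=TU$ be a Borel subgroup, with maximal torus $T$ and unipotent radical $U$, and let $\be=\te\oplus\gt u$ be its Lie algebra. Then $(\be,\gt u)=0$ and every orbit meets $\be$. Let $H_1,\dots,H_l$ be homogeneous generators of $\gS(\g)^\g$, and put $\pi=(H_1,\dots,H_l)\!:\g\to\bbk^l$. We need the following classical facts, see e.g.~\cite{ko}. Each fibre of $\pi$ is a finite union of orbits, the morphism $\pi|_\te$ is finite, $\pi(h+n)=\pi(h)$ for $h\in\te$ and $n\in\gt u$, and $\textsl{d}_xH_j\in\g^x$. The algebra $\gF_a$ is generated by the coefficients of $H_1(x+ta),\dots,H_l(x+ta)$, regarded as polynomials in $t$.

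\begin{df}
Let $\gA\subset\gS(\g)$ be a subalgebra and $Y\subset\g$ a subvariety. The {\it fibres of $\gA$ in $Y$\/} are the sets $\{y'\in Y\mid F(y')=F(y)\ \text{for all}\ F\in\gA\}$ with $y\in Y$.
\end{df}

A subvariety $Z$ of an orbit $\co$ is {\it isotropic\/} if $\omega_z$ vanishes on $T_zZ$ for generic points $z$ of each irreducible component of $Z$. If, in addition, $Z$ has pure dimension $\frac12\dim\co$, then it is {\it Lagrangian}.

\begin{lm}  \label{lm-fibres}
Let $\gA\subset\gS(\g)$ be a finitely generated Poisson-commutative subalgebra whose fibres in $\co$ are all isotropic. Then $\gA$ is complete on $\co$ and these fibres are Lagrangian.
\end{lm}
\begin{proof}
Poisson-commutativity gives $\trdeg(\gA|_\co)\le\frac12\dim\co$. Therefore any irreducible component $Z$ of a fibre satisfies
$\frac12\dim\co\ge\dim Z\ge\dim\co-\trdeg(\gA|_\co)\ge\frac12\dim\co$.
\end{proof}

\subsection{Pencils of skew-symmetric forms}
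Let $V$ be a finite-dimensional vector space over an algebraically closed field $K\supset\bbk$. We regard a skew-symmetric form $\ap$ on $V$ also as a map $V\to V^*$. The image of this map is the annihilator of $\ker\ap$, and it carries the non-degenerate form $\omega_\ap(\ap\xi,\ap\eta)=\ap(\xi,\eta)$. For $\ap=\hat x$, we get $\Ima\ap=[\g,x]$ and $\omega_\ap=\omega_x$.

Let $\beta$ be another skew-symmetric form on $V$. By the Jordan--Kronecker theorem \cite[Thm~1]{th}, $V$ is a direct sum of {\it blocks\/} that are pairwise orthogonal with respect to both forms and are of two kinds. On a {\it Jordan block}, at least one of $\ap,\beta$ is non-degenerate. A {\it Kronecker block\/} has a basis $p_1,\dots,p_k,q_0,\dots,q_k$ with $k\ge0$ in which the only non-zero pairings, up to skew-symmetry, are
\[
    \ap(p_i,q_{i-1})=\beta(p_i,q_i)=1, \qquad 1\le i\le k.
\]
Let $t$ be an indeterminate. Consider $\ap+t\beta$ as a form over $K(t)$ and set
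\[
   W=\{v\in\Ima\ap\mid v\in\Ima(\ap+t\beta)\}\subset V^*, \qquad d=\rk\ap-\dim_K W.
\]

\begin{prop}  \label{prop-pencil}
Suppose that
\begin{equation} \label{eq-const}
    \omega_{\ap+t\beta}(v,w)=\omega_\ap(v,w) \quad\text{for all } v,w\in W.
\end{equation}
Then
\begin{itemize}
\item[\sf (i)] $\rk(\ap+\lb\beta)=\rk\ap+\rk\beta-2d$ for every $\lb\in K^\times$;
\item[\sf (ii)] the restriction of the form $\beta$ to $\ker\ap$ has a kernel of dimension $\dim\ker(\ap+\beta)$;
\item[\sf (iii)] the subspace $W\cap\Ima\beta$ is $\omega_\ap$-isotropic, and any $\omega_\ap$-isotropic subspace of\/ $\Ima\ap\cap\Ima\beta$ has dimension at most $d$.
\end{itemize}
\end{prop}
\begin{proof}
The space $W$ is the direct sum of the analogous spaces for the blocks, and \eqref{eq-const} holds for each block. Assume first that $V$ is a single block.

If $\beta$ is non-degenerate, then $W=\Ima\ap$ and the left-hand side of \eqref{eq-const} vanishes at $t=\infty$. Hence $\ap=0$. If $\ap$ is non-degenerate, then $W=V^*$, and \eqref{eq-const} says that $\ap+t\beta$ and $\ap$ have the same inverse. Hence $\beta=0$.

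On a Kronecker block, every non-trivial linear combination of $\ap$ and $\beta$ has rank $2k$, and $\ker(\ap+t\beta)$ is spanned by $\sum_j(-t)^{k-j}q_j$. Thus $v\in V^*$ lies in $\Ima(\ap+t\beta)$ if and only if it annihilates every $q_j$. It follows that $W=\langle\ap q_0,\dots,\ap q_{k-1}\rangle_K$. This space is isotropic and has dimension $k$.

In general, we obtain $V=V_{\sf Kr}\oplus V_0\oplus V_\infty$, where $V_{\sf Kr}$ is the sum of the Kronecker blocks, $\ap=0$ and $\beta$ is non-degenerate on $V_0$, while $\beta=0$ and $\ap$ is non-degenerate on $V_\infty$. Moreover, $d$ is the sum of the numbers $k$ over the Kronecker blocks. Therefore
\[
  \rk\ap=2d+\dim V_\infty,\quad \rk\beta=2d+\dim V_0,\quad
  \rk(\ap+\lb\beta)=2d+\dim V_0+\dim V_\infty
\]
for $\lb\ne0$, which is {\sf (i)}. The space $\ker\ap$ is the sum of $V_0$ and one line from each Kronecker block. Hence both dimensions in {\sf (ii)} equal the number of Kronecker blocks. Finally, $\Ima\ap\cap\Ima\beta$ lies in $\ap(V_{\sf Kr})$, a symplectic space of dimension $2d$ that meets $W$ in an isotropic subspace. This proves {\sf (iii)}.
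\end{proof}

\section{The Kirillov--Kostant form on isospectral families}
\label{sect:2}

\noindent
It is convenient to handle two-parameter families of elements of $\g$ algebraically. By a {\it differential field\/} we mean a field $K\supset\bbk$ with two commuting $\bbk$-linear derivations $\partial_1,\partial_2$. Its {\it constants\/} are the elements killed by both derivations. The derivations extend uniquely to the algebraic closure $\overline K$, where they still commute. An element that is algebraic over the constants is a constant, so the constants of $\overline K$ form an algebraically closed field $C$.

For a $\bbk$-algebra $R$, write $\g(R)=\g\otimes_\bbk R$. We regard $G$ as a group of matrices. If $g$ is a $K$-point of a closed subgroup $Q\subset G$ and $\partial$ is a $\bbk$-derivation of $K$, then $(\partial g)g^{-1}$ and $g^{-1}\partial g$ belong to $(\Lie Q)(K)$.

\begin{lm}  \label{lm-iso}
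The following conditions on $y\in\g(K)$ are equivalent:
\begin{itemize}
\item[\sf (i)] $H_1(y),\dots,H_l(y)$ are constants;
\item[\sf (ii)] $y=g_0cg_0^{-1}$ for some $g_0\in G(\overline K)$ and $c\in\be(C)$;
\item[\sf (iii)] there are $\xi_1,\xi_2\in\g(K)$ such that $\partial_iy=[\xi_i,y]$ for $i=1,2$.
\end{itemize}
\end{lm}
\begin{proof}
If {\sf (i)} holds, then the fibre of $\pi$ through $y$ is defined over $C$. It is the union of the orbits of finitely many points of $\be(C)$, and this remains true over $\overline K$. Hence {\sf (ii)} holds. Given {\sf (ii)}, the linear equations in {\sf (iii)} have the solutions $\xi_i=(\partial_ig_0)g_0^{-1}$ over $\overline K$, so they are solvable over $K$. Finally, {\sf (iii)} implies that $\partial_iH_j(y)=(\textsl{d}_yH_j,[\xi_i,y])=0$.
\end{proof}

\begin{df}
An element $y\in\g(K)$ satisfying these conditions is said to be {\it isospectral}. For such $y$, set
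\begin{equation} \label{eq-Om}
   \Omega(y)=\omega_y(\partial_1y,\partial_2y)=(y,[\xi_1,\xi_2])=(\xi_1,\partial_2y)=-(\xi_2,\partial_1y)\in K.
\end{equation}
\end{df}

The value $\Omega(y)$ does not depend on the choice of $\xi_1,\xi_2$ and does not change under extensions of differential fields. If $\kappa$ is a constant, then $\Omega(\kappa y)=\kappa\,\Omega(y)$. If $y$ has constant coordinates, then $\Omega(y)=0$.

When $y$ degenerates to a smaller orbit, the elements $\xi_i$ may acquire poles. The next formula avoids them. For $g=1$, it expresses the well-known fact that $\co\cap\be$ is isotropic in $\co$, cf.~\cite[Sect.~3.3]{cg}.

\begin{lm}  \label{lm-borel}
Let $y\in\g(K)$ be isospectral. Suppose that $g\in G(K)$ and $g^{-1}yg\in\be(K)$. Set $\gamma_i=(\partial_ig)g^{-1}$. Then
\begin{equation} \label{eq-borel}
    \Omega(y)=(\partial_2y,\gamma_1)-(\partial_1y,\gamma_2)-(y,[\gamma_1,\gamma_2]).
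\end{equation}
\end{lm}
\begin{proof}
We may assume that $K=\overline K$. Write $y=g_0cg_0^{-1}$ as in Lemma~\ref{lm-iso}. If $g=g_0$, then one can take $\xi_i=\gamma_i$, and \eqref{eq-borel} follows from \eqref{eq-Om}. It remains to show that the right-hand side is the same for $g$ and for $g_0$. Since $\partial_1\gamma_2-\partial_2\gamma_1=[\gamma_1,\gamma_2]$, it equals
\[
    \partial_2\theta_1(g)-\partial_1\theta_2(g), \quad\text{where }\ \theta_i(g)=(y,(\partial_ig)g^{-1}).
\]
By the Bruhat decomposition, $g=g_0u\dot wb$ with $u\in U(K)$, $b\in B(K)$, and $\dot w\in G(\bbk)$. As $\partial_i\dot w=0$, the Leibniz rule gives
\[
   \theta_i(g)=\theta_i(g_0)+\bigl(c,(\partial_iu)u^{-1}\bigr)+\bigl(g^{-1}yg,\,b^{-1}\partial_ib\bigr).
\]
Let $h$ be the $\te$-component of $g^{-1}yg$ and $s$ the $T$-component of $b$. Because $(\be,\gt u)=0$, we obtain
\[
   \theta_i(g)-\theta_i(g_0)=(h,s^{-1}\partial_is).
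\]
Now $\pi(h)=\pi(y)\in C^l$ and $\pi|_\te$ is finite, so that $h\in\te(C)$. Furthermore, $\partial_2(s^{-1}\partial_1s)=\partial_1(s^{-1}\partial_2s)$, since $T$ is commutative. Thus $\partial_2(h,s^{-1}\partial_1s)=\partial_1(h,s^{-1}\partial_2s)$, and we are done.
\end{proof}

\subsection{Specialisation}
From now on, $K$ is an algebraically closed differential field. Let $\partial_i$ act on the field of Laurent series $K((\eps))$ coefficientwise. For $\lb\in K$, the derivations
\[
     D_i=\partial_i-(\partial_i\lb)\frac{\textsl{d}}{\textsl{d}\eps}, \qquad i=1,2,
\]
commute, agree with $\partial_i$ on $K$, and kill $\lb+\eps$. Denote by $K_\lb$ the field $K((\eps))$ equipped with $D_1,D_2$. In particular, the derivations of $K_0$ are the coefficientwise ones.

\begin{prop}  \label{prop-spec}
Suppose that $y\in\g(K[[\eps]])$ is isospectral over $K_\lb$. Then
\begin{itemize}
\item[\sf (i)] $\Omega(y)\in K[[\eps]]$;
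\item[\sf (ii)] if $\lb=0$, then $y(0)\in\g(K)$ is isospectral and the constant term of\/ $\Omega(y)$ is $\Omega(y(0))$.
\end{itemize}
\end{prop}
\begin{proof}
By Puiseux's theorem, there are $m\ge1$ and $g\in G(K((\tau)))$, where $\tau^m=\eps$, such that $g^{-1}yg\in\be(K((\tau)))$. Since $G/B$ is projective and $G\to G/B$ is Zariski locally trivial, we have $G(K((\tau)))=G(K[[\tau]])\,B(K((\tau)))$. Hence we may assume that $g\in G(K[[\tau]])$.

For $\bbk$-derivations $D,D'$ of $K((\tau))$, set
\[
  E(D,D')=\bigl(D'y,(Dg)g^{-1}\bigr)-\bigl(Dy,(D'g)g^{-1}\bigr)-\bigl(y,[(Dg)g^{-1},(D'g)g^{-1}]\bigr).
\]
This expression is alternating and $K((\tau))$-bilinear. It lies in $K[[\tau]]$ whenever $D$ and $D'$ preserve $K[[\tau]]$. The extension of $D_i$ to $K((\tau))$ is $\partial_i+c_i\delta$, where $\partial_i$ acts coefficientwise, $\delta=\textsl{d}/\textsl{d}\tau$, and $c_i=-\frac1m(\partial_i\lb)\tau^{1-m}$. By Lemma~\ref{lm-borel},
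\[
   \Omega(y)=E(D_1,D_2)=E(\partial_1,\partial_2)+c_1E(\delta,\partial_2)+c_2E(\partial_1,\delta)\in\tau^{1-m}K[[\tau]].
\]
At the same time, $\Omega(y)$ is a Laurent series in $\tau^m$. This proves {\sf (i)}.

Let $\lb=0$. Then $\Omega(y)=E(\partial_1,\partial_2)$, and evaluation at $\tau=0$ commutes with $\partial_1$ and $\partial_2$. Hence $y(0)$ is isospectral, and {\sf (ii)} follows from Lemma~\ref{lm-borel} applied to $y(0)$ and $g(0)$.
\end{proof}

Make $K(t)$ a differential field by declaring $t$ to be a constant.

\begin{thm}  \label{thm-lin}
Let $x,a\in\g(K)$ be such that $x+ta$ is isospectral over $K(t)$. Then $x$ and $a$ are isospectral, and
\[
      \Omega(x+ta)=\Omega(x)+t\,\Omega(a).
\]
\end{thm}
\begin{proof}
Set $\varphi=\Omega(x+ta)\in K(t)$. For each $\lb\in K$, the substitution $t=\lb+\eps$ is an embedding of differential fields $K(t)\subset K_\lb$. By Proposition~\ref{prop-spec}, $\varphi$ has no pole at $\lb$. Hence $\varphi$ is a polynomial. By the same proposition, $x$ is isospectral and $\varphi(0)=\Omega(x)$.

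The substitution $t=\eps^{-1}$ embeds $K(t)$ into $K_0$, and $\eps\,\varphi(\eps^{-1})=\Omega(a+\eps x)$. Using Proposition~\ref{prop-spec} once more, we see that $a$ is isospectral and that $\eps\,\varphi(\eps^{-1})$ is a power series with constant term $\Omega(a)$. Thus $\deg\varphi\le1$ and the coefficient of $t$ is $\Omega(a)$.
\end{proof}

\subsection{Generic points}  \label{subs:gen}
Let $Z$ be an irreducible subvariety of an orbit $\co$. Take $K=\overline{\bbk(Z)}$ and let $\bx\in\g(K)$ be the generic point of $Z$, so that $F(\bx)=F|_Z$ for $F\in\gS(\g)$. The map $\partial\mapsto\partial\bx$ identifies the $K$-space of $\bbk$-derivations of $K$ with $T_\bx Z\subset[\g(K),\bx]$. If $f_1,\dots,f_n$ is a transcendence basis of $\bbk(Z)$, then the derivations $\partial/\partial f_j$ commute and form a basis of this space. Any two of them make $K$ a differential field over which $\bx$ is isospectral. The variety $Z$ is isotropic if and only if $\Omega(\bx)=0$ for all these pairs.

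Consider the following property of a subalgebra $\gA\subset\gS(\g)$ containing $\gS(\g)^\g$:
\begin{itemize}
\item[{\sf (Iso)}] if $K$ is an algebraically closed differential field, $x\in\g(K)$, and $F(x)$ is a constant for every $F\in\gA$, then $\Omega(x)=0$.
\end{itemize}
Taking for $Z$ an irreducible component of a fibre of $\gA$ and using Lemma~\ref{lm-fibres}, we obtain our criterion of completeness.

\begin{lm}  \label{lm-crit}
A finitely generated Poisson-commutative subalgebra with property {\sf (Iso)} is complete on every orbit, and all its fibres in every orbit are Lagrangian. \qed
\end{lm}

\section{Regular shifts and Lagrangian fibres}
\label{sect:3}

\noindent
Take any $a\in\g$. Suppose that $x\in\g(K)$ and that $F(x)$ is a constant for every $F\in\gF_a$. This means exactly that $x+ta$ is isospectral. Since $\Omega(a)=0$, Theorem~\ref{thm-lin} yields
\begin{equation} \label{eq-main}
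     \Omega(x+ta)=\Omega(x) \ \text{ in } K(t), \qquad \Omega(a+\eps x)=\eps\,\Omega(x) \ \text{ in } K_0.
\end{equation}

\begin{thm}  \label{thm-reg}
Let $a\in\g$ be regular and let $\co\subset\g$ be an arbitrary orbit. Then $\gF_a$ is complete on $\co$, and every fibre of $\gF_a$ in $\co$ is Lagrangian.
\end{thm}
\begin{proof}
By Lemma~\ref{lm-crit}, it suffices to verify {\sf (Iso)}. Let $x$ be as above. Set $R=K[[\eps]]$ and $y=a+\eps x\in\g(R)$. The rank of $\ad y$ over $K((\eps))$ is at most $\dim\g-l$. Since $a$ is regular, the reduction of $\ad y$ modulo $\eps$ has rank exactly $\dim\g-l$. Hence all non-zero elementary divisors of $\ad y$ over $R$ are units, and
\[
    [\g(K((\eps))),y]\cap\g(R)=[\g(R),y].
\]
As $y$ is isospectral, $\partial_ix=\eps^{-1}\partial_iy$ belongs to the left-hand side. Therefore $\partial_iy=[\eps\xi_i,y]$ with $\xi_i\in\g(R)$. By \eqref{eq-main},
\[
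    \eps\,\Omega(x)=\Omega(y)=\eps^2(y,[\xi_1,\xi_2])\in\eps^2R.
\]
Since $\Omega(x)\in K$, it must be zero.
\end{proof}

\begin{cl}  \label{cl-Y}
Let $Y\subset\g$ be an irreducible closed $G$-stable subvariety, and let $2r$ be the maximal dimension of an orbit in $Y$. If $a$ is regular, then $\trdeg(\gF_a|_Y)=\dim Y-r$ and every fibre of $\gF_a$ in $Y$ has pure dimension $r$.
\end{cl}
\begin{proof}
A fibre of $\gF_a$ lies in a fibre of $\pi$ and therefore meets only finitely many orbits. By Theorem~\ref{thm-reg}, its dimension is at most $r$, with equality if it meets an orbit of dimension $2r$. The latter is the case for generic fibres. Hence $\trdeg(\gF_a|_Y)=\dim Y-r$, and no component of a fibre can have dimension less than $r$.
\end{proof}

\begin{rmk}
For $Y=\g$, Corollary~\ref{cl-Y} says that the standard generators of $\gF_a$ form a regular sequence. This is the theorem of Moreau~\cite{mo}, whose proof rests on the geometry of the nilpotent bicone~\cite{cm09}. The fibres of $\gF_a$ in $\g$ are studied further in~\cite{cr}.
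\end{rmk}

\section{Arbitrary shifts and Elashvili's conjecture}
\label{sect:4}

\noindent
For $a,x\in\g$, let $\bar a$ denote the linear form $(a,\cdot\,)$ on $\g^x$. Its stabiliser $(\g^x)^{\bar a}$ is the kernel of the restriction of the form $\hat a$ to $\g^x$.

\begin{thm}  \label{thm-all}
Let $a\in\g$ be an arbitrary element and $\co\subset\g$ an arbitrary orbit. For all $x$ in a dense open subset of $\co$, one has
\begin{itemize}
\item[\sf (i)] $\trdeg(\gF_a|_\co)=\frac12\bigl(\dim\co+\dim Ga-\dim G(x+\lb a)\bigr)$ for every $\lb\in\bbk^\times$;
\item[\sf (ii)] $\dim(\g^x)^{\bar a}=\dim\g^{x+a}$.
\end{itemize}
Furthermore,
\begin{itemize}
\item[\sf (iii)] $\gF_a|_\co$ has the maximal transcendence degree among the Poisson-commutative subalgebras of\/ $\bbk(\co)^{G^a}$, and generic fibres of\/ $\mathsf{alg}\langle\gF_a,\g^a\rangle$ in $\co$ are isotropic.
\end{itemize}
\end{thm}
\begin{proof}
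Use the notation of Section~\ref{subs:gen} with $Z=\co$. We are going to apply Proposition~\ref{prop-pencil} to the forms $\ap=\hat\bx$ and $\beta=\hat a$ on $V=\g(K)$. Set $r=\trdeg(\gF_a|_\co)$ and choose the transcendence basis $f_1,\dots,f_n$ of $\bbk(\co)$ so that $f_1,\dots,f_r\in\gF_a|_\co$. The vectors $v_j=\partial\bx/\partial f_j$ form a basis of $\Ima\ap$.

Take $i,j>r$, not necessarily distinct, and let $\partial_1=\partial/\partial f_i$, $\partial_2=\partial/\partial f_j$. These derivations kill $\gF_a|_\co$, which is algebraic over $\bbk(f_1,\dots,f_r)$. Hence $\bx+ta$ is isospectral. By Lemma~\ref{lm-iso}, the vector $v_i=\partial_1(\bx+ta)$ lies in $\Ima(\ap+t\beta)$, i.e., $v_i\in W$. The first equality in \eqref{eq-main} reads
\[
      \omega_{\ap+t\beta}(v_i,v_j)=\omega_\ap(v_i,v_j).
\]
Conversely, let $\partial$ be a $\bbk$-derivation of $K$ such that $\partial\bx\in W$, and put $\partial t=0$. Then
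\[
    \partial H_k(\bx+ta)=(\textsl{d}_{\bx+ta}H_k,\partial\bx)=0 \quad\text{for all } k.
\]
Thus $\partial$ kills $\gF_a|_\co$, and $\partial\bx$ is a linear combination of $v_{r+1},\dots,v_n$. We have shown that $W=\langle v_{r+1},\dots,v_n\rangle_K$, that $d=r$, and that \eqref{eq-const} holds.

Now Proposition~\ref{prop-pencil} gives {\sf (i)} and {\sf (ii)} at the point $\bx$, for all $\lb\in K^\times$. The pairs $(x,\lb)$ violating one of these two equalities are described by rank conditions and form a constructible subset of $\co\times\mathbb G_m$. This subset has no points over the generic point of $\co$. Hence its projection to $\co$ is not dense, which proves {\sf (i)} and {\sf (ii)}.

Let $\eus B\subset\bbk(\co)^{G^a}$ be a Poisson-commutative subalgebra. The values at $\bx$ of the Hamiltonian vector fields of $\eus B$ span an isotropic subspace of $\Ima\ap$ of dimension $\trdeg\eus B$. Since $\{\eus B,\g^a\}=0$, this subspace lies in $\g^a(K)^\perp=\Ima\beta$. Next, the tangent space at $\bx$ to the fibre of $\mathsf{alg}\langle\gF_a,\g^a\rangle$ is $W\cap\Ima\beta$. Both assertions of {\sf (iii)} now follow from Proposition~\ref{prop-pencil}{\sf (iii)}.
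\end{proof}

The function $x\mapsto\dim G(x+a)$ attains its maximum on a dense open subset of $\co$. Therefore {\sf (i)} implies the formula stated in the Introduction. Note its symmetry:
$\trdeg(\gF_a|_{Gx})=\trdeg(\gF_x|_{Ga})$ for all $a,x\in\g$. For regular elements, compare \cite[Thm~2.3]{py}.

\begin{cl}[Elashvili's conjecture]  \label{cl-el}
One has $\ind\g^x=\rk\g$ for every $x\in\g$. Moreover, for any regular $a$ and any orbit $\co$, the equality $\dim(\g^x)^{\bar a}=\rk\g$ holds for generic $x\in\co$.
\end{cl}
\begin{proof}
Let $a$ be regular and let $x\in\co$ be as in Theorem~\ref{thm-all}. The element $x+\lb a$ is regular for almost all $\lb$. By part {\sf (i)}, it is then regular for all $\lb\ne0$. By part {\sf (ii)}, $\dim(\g^x)^{\bar a}=l$, whence $\ind\g^x\le l$. The opposite inequality $\ind\g^x\ge\ind\g=l$ is Vinberg's, see \cite[Cor.~1.7]{p03}. Finally, $\ind\g^x$ depends only on the orbit of $x$.
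\end{proof}

\begin{cl}  \label{cl-iff}
Suppose that $\g$ is simple and $\co\ne\{0\}$. Then $\gF_a$ is complete on $\co$ if and only if $a$ is regular.
\end{cl}
\begin{proof}
One implication is Theorem~\ref{thm-reg}. Suppose that $\gF_a$ is complete on $\co$. For generic $x\in\co$, the differentials $\textsl{d}_xF$ with $F\in\gF_a$, together with $\g^x$, span a maximal $\hat x$-isotropic subspace of $\g$. Since $\{\gF_a,\g^a\}=0$, this subspace is $\hat x$-orthogonal to $\g^a$ and hence contains $\g^a$. Thus $(x,[\g^a,\g^a])=0$ for all $x\in\co$. As $\co$ spans $\g$, the algebra $\g^a$ is Abelian, and $\dim\g^a=\ind\g^a=l$.
\end{proof}

\begin{ex}
Let $\co\subset\gt{gl}_n$ be the orbit of idempotents of rank $p$ and let $a$ be an idempotent of rank $q$, where $p\le q\le n-p$. For generic $x\in\co$, the matrix $x+a$ is semisimple. It has the eigenvalues $1$ and $0$ with multiplicities $q-p$ and $n-p-q$, and $2p$ further simple eigenvalues. Theorem~\ref{thm-all} gives
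\[
  \trdeg(\gF_a|_\co)=p(n-p)+q(n-q)-\tfrac12\bigl(n^2-2p-(q-p)^2-(n-p-q)^2\bigr)=p.
\]
\end{ex}

\section{Limit subalgebras and Gelfand--Tsetlin systems}
\label{sect:5}

\noindent
Let $\h$ be the Lie algebra of a connected reductive subgroup of $G$, and assume that $(\ ,\ )$ is non-degenerate on $\h$. Write $x_\h$ for the orthogonal projection of $x$ to $\h$. Then $F(x)=F(x_\h)$ for $F\in\gS(\h)\subset\gS(\g)$. If $y\in\h(K)$ and $\partial_iy=[\xi_i,y]$ with $\xi_i\in\g(K)$, then also $\partial_iy=[(\xi_i)_\h,y]$. Consequently, for elements of $\h(K)$, isospectrality and the value of $\Omega$ are the same in $\h$ and in $\g$.

We need the standard formal version of a transversal slice.

\begin{lm}  \label{lm-slice}
Let $a\in\g$ and $\g=[\g,a]\oplus\gt s$. For any $x\in\g(K)$, there are $g\in G(K[[\eps]])$ and $z\in\gt s(K[[\eps]])$ such that $a+\eps x=g(a+\eps z)g^{-1}$, $g(0)=1$, and $z(0)$ is the $\gt s$-component of $x$.
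\end{lm}
\begin{proof}
Conjugating a series with constant term $a$ by $\exp(\eps^k\xi)$ adds $[\xi,a]$ to the coefficient of $\eps^k$ and preserves the lower coefficients. Use this to move the coefficients of $\eps,\eps^2,\dots$ into $\gt s(K)$, one after another.
\end{proof}

\begin{prop}  \label{prop-step}
Let $x\in\g(K)$. Suppose that one of the following holds:
\begin{itemize}
\item[\sf (i)] $\h=\g^a$ for a semisimple $a\in\g$, and $x+ta$ is isospectral;
\item[\sf (ii)] $\h=\g^\vartheta$ for an involution $\vartheta$ of $G$ preserving $(\ ,\ )$, and $x_\h+t(x-x_\h)$ is isospectral.
\end{itemize}
Then $x$ and $x_\h$ are isospectral and\/ $\Omega(x)=\Omega(x_\h)$.
\end{prop}
\begin{proof}
{\sf (i)} Apply Lemma~\ref{lm-slice} with $\gt s=\h$, so that $z(0)=x_\h$. The element $y=a+\eps z$ is isospectral over $K_0$, being conjugate to $a+\eps x$. Write $\partial_iy=[\xi_i,y]$ with $\xi_i\in\h(K_0)$. Since $a$ is central in $\h$, we have $\partial_iz=[\xi_i,z]$ and $\Omega(y)=\eps\,\Omega(z)$. Set $\eta_i=g^{-1}\partial_ig$. Then $\partial_i(a+\eps x)=g[\xi_i+\eta_i,y]g^{-1}$, and therefore
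\[
  \Omega(a+\eps x)=(y,[\xi_1+\eta_1,\xi_2+\eta_2])
  =\eps\,\Omega(z)+(\eta_1,\partial_2y)-(\eta_2,\partial_1y)+(y,[\eta_1,\eta_2]).
\]
Both $\eta_i$ and $\partial_iy$ lie in $\eps\,\g(K[[\eps]])$, so the last three terms are divisible by $\eps^2$. By \eqref{eq-main}, the left-hand side equals $\eps\,\Omega(x)$. Thus $\Omega(x)$ is the constant term of $\Omega(z)$, which is $\Omega(x_\h)$ by Proposition~\ref{prop-spec}{\sf (ii)}.

{\sf (ii)} Set $x'=x-x_\h$. Applying Theorem~\ref{thm-lin} to both sides of $x_\h+tx'=x+(t-1)x'$, we see that $x_\h,x',x$ are isospectral and $\Omega(x)=\Omega(x_\h)+\Omega(x')$. Finally,
$\Omega(x')=\Omega(\vartheta x')=\Omega(-x')=-\Omega(x')$, whence $\Omega(x')=0$.
\end{proof}

\subsection{Limits of MF-subalgebras}
Consider a chain $\g=\el_0\supset\el_1\supset\dots\supset\el_m$ and elements $a_i\in\el_i$ with the following properties: for $i<m$, the element $a_i$ is semisimple and $\el_{i+1}=\el_i^{a_i}$; the element $a_m$ is regular in $\el_m$. Let $\gF_{a_0,\dots,a_m}\subset\gS(\g)$ be generated by the MF-subalgebras $\gF_{a_i}(\el_i)\subset\gS(\el_i)$, $0\le i\le m$. This algebra is Poisson-commutative, because $\gF_{a_i}(\el_i)$ consists of $\el_{i+1}$-invariants for $i<m$.

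Vinberg~\cite{vi} introduced the limits $\lim_{t\to0}\gF_{a(t)}$, where $a(t)$ is a polynomial curve in $\te$ that is regular for generic $t$. By Shuvalov's theorem~\cite{sh}, each such limit is an algebra $\gF_{a_0,\dots,a_m}$ with $\el_m=\te$. These limits are known to be complete on regular orbits, see \cite[Remark~4.2]{py}.

\begin{thm}  \label{thm-lim}
The algebra $\gF_{a_0,\dots,a_m}$ is complete on every orbit, and all its fibres in every orbit are Lagrangian.
\end{thm}
\begin{proof}
We check {\sf (Iso)} by induction on $m$. For $m=0$, this is done in the proof of Theorem~\ref{thm-reg}. Let $m>0$ and suppose that all elements of $\gF_{a_0,\dots,a_m}$ take constant values at $x\in\g(K)$. Proposition~\ref{prop-step}{\sf (i)} gives $\Omega(x)=\Omega(x_{\el_1})$. The latter vanishes by the inductive hypothesis for $\gF_{a_1,\dots,a_m}\subset\gS(\el_1)$.
\end{proof}

\subsection{Gelfand--Tsetlin subalgebras}
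Let $\g_n$ be $\gt{gl}_n$ or $\gt{so}_n$, equipped with the trace form. Here $\gt{so}_n$ consists of skew-symmetric matrices, and $\g_{k-1}\subset\g_k$ consists of the matrices with zero first row and column. The {\it Gelfand--Tsetlin subalgebra\/} $\eus C\subset\gS(\g_n)$ is generated by the algebras $\gS(\g_k)^{\g_k}$ with $k\le n$. It is Poisson-commutative, and its completeness on all orbits is proved in~\cite{py}.

\begin{thm}  \label{thm-gt}
Every fibre of\/ $\eus C$ in every adjoint orbit of\/ $\gt{gl}_n$ or $\gt{so}_n$ is Lagrangian.
\end{thm}
\begin{proof}
For $\gt{gl}_n$, the algebra $\eus C$ is one of Vinberg's limits \cite[6.4]{vi}, and Theorem~\ref{thm-lim} applies. For $\gt{so}_n$, we check {\sf (Iso)} by induction. The algebra $\gt{so}_2$ is Abelian, so $\Omega=0$ there. Let $n>2$. Then $\h=\gt{so}_{n-1}$ is the fixed point algebra of conjugation by $\mathrm{diag}(-1,1,\dots,1)$. Expansion along the first row and column shows that
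\[
   \det\bigl(\mu I-x_\h-t(x-x_\h)\bigr)=(1-t^2)\det(\mu I-x_\h)+t^2\det(\mu I-x).
\]
Suppose that all elements of $\eus C$ take constant values at $x\in\gt{so}_n(K)$. Then the characteristic polynomial of $x_\h+t(x-x_\h)$ has constant coefficients. All invariants of $\gt{so}_n$ are integral over the algebra generated by these coefficients, so this element is isospectral. By Proposition~\ref{prop-step}{\sf (ii)} and induction, $\Omega(x)=\Omega(x_\h)=0$.
\end{proof}

\begin{rmk}
The proof of Corollary~\ref{cl-Y} applies without change to the algebras of Theorems~\ref{thm-lim} and~\ref{thm-gt}. For $\eus C$ and $Y=\gt{gl}_n$, one recovers Ovsienko's theorem~\cite{ov}. Fibres of the complex orthogonal system are studied in~\cite{ce}. For the isotropy of the fibres of the real Gelfand--Tsetlin system on orbits of ${\rm U}_n$, see~\cite{cko}.
\end{rmk}

\subsection{Special fibres for a singular shift}
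If $a$ is regular or semisimple, then {\bf all} fibres of $\mathsf{alg}\langle\gF_a,\g^a\rangle$ in any orbit are isotropic. This follows from Theorem~\ref{thm-reg} and Proposition~\ref{prop-step}{\sf (i)}, respectively. For an arbitrary $a$, the word ``generic'' cannot be dropped from Theorem~\ref{thm-all}{\sf (iii)}.

\begin{ex}
Let $\g$ be of type ${\sf G}_2$, so that $H_1(x)=(x,x)$ and $\deg H_2=6$. Let $\{e,h,f\}$ be a subregular $\gt{sl}_2$-triple and take $a=e$. Then $\dim[\g,e]=10$, $\g=[\g,e]\oplus\g^f$, and the eigenvalues of $\ad h$ on $\g^f$ are $-2,-2,-2,-4$. Give the corresponding coordinates $z_1,\dots,z_4$ on $\g^f$ the weights $2,2,2,3$. The polynomial $H_2(e+z)$ is weighted homogeneous of weight $6$. Hence it is the sum of $cz_4^2$, where $c\in\bbk$, and a cubic form in $z_1,z_2,z_3$.

Take $x\in[\g,e]$. By Lemma~\ref{lm-slice}, $e+\eps x$ is conjugate to an element of $e+\eps^2\g^f[[\eps]]$. Therefore
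$H_2(e+\eps x)\equiv c\,\eps^4(c_0+c_1\eps)^2 \pmod{\eps^6}$ for some $c_0,c_1\in\bbk$. It follows that
\[
   H_1(e+\eps x)=H_1(x)\,\eps^2, \qquad H_2(e+\eps x)=P(x)\,\eps^4+Q(x)\,\eps^5+H_2(x)\,\eps^6,
\]
where $P,Q$ are polynomials on $[\g,e]$ and $Q$ vanishes wherever $P$ does. The cone
\[
    X=\{x\in[\g,e]\mid H_1(x)=H_2(x)=P(x)=0\}
\]
has dimension at least $7$, and all functions from $\gF_e$ and $\g^e$ are constant on it. It lies in the union of the finitely many nilpotent orbits, each of dimension at most $12$. Thus, in one of these orbits, $\mathsf{alg}\langle\gF_e,\g^e\rangle$ has a fibre that is not isotropic.
\end{ex}

\begin{thebibliography}{CRR18}

\bibitem[BKV19]{bkv} {\sc D.~Baraglia, M.~Kamgarpour}, and {\sc R.~Varma}. Complete integrability of the parahoric Hitchin system, {\it Int. Math. Res. Not.} (2019); arXiv:1608.05454.

\bibitem[B91]{bols} {\sc A.~Bolsinov}. Commutative families of functions related to consistent Poisson brackets, {\it Acta Appl. Math.}, {\bf 24} (1991), 253--274.

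\bibitem[CM09]{cm09} {\sc J.-Y.~Charbonnel} and {\sc A.~Moreau}. Nilpotent bicone and characteristic submodule of a reductive Lie algebra, {\it Transform. Groups}, {\bf 14} (2009), 319--360.

\bibitem[CM10]{cm10} {\sc J.-Y.~Charbonnel} and {\sc A.~Moreau}. The index of centralizers of elements of reductive Lie algebras, {\it Doc. Math.}, {\bf 15} (2010), 387--421.

\bibitem[CKO20]{cko} {\sc Y.~Cho, Y.~Kim}, and {\sc Y.-G.~Oh}. Lagrangian fibers of Gelfand--Cetlin systems, {\it Adv. Math.}, {\bf 372} (2020); arXiv:1911.04132.

\bibitem[CG97]{cg} {\sc N.~Chriss} and {\sc V.~Ginzburg}. {\it Representation theory and complex geometry}, Birkh\"auser, Boston, 1997.

\bibitem[CE18]{ce} {\sc M.~Colarusso} and {\sc S.~Evens}. The complex orthogonal Gelfand--Zeitlin system, arXiv:1808.04424.

\bibitem[CRR18]{crr} {\sc P.~Crooks, S.~Rosemann}, and {\sc M.~R\"oser}. Slodowy slices and the complete integrability of Mishchenko--Fomenko subalgebras on regular adjoint orbits, arXiv:1803.04942.

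\bibitem[CR20]{cr} {\sc P.~Crooks} and {\sc M.~R\"oser}. On the fibres of Mishchenko--Fomenko systems, {\it Doc. Math.}, {\bf 25} (2020); arXiv:1907.04429.

\bibitem[FFT10]{fft} {\sc B.~Feigin, E.~Frenkel}, and {\sc V.~Toledano Laredo}. Gaudin models with irregular singularities, {\it Adv. Math.}, {\bf 223} (2010), 873--948.

\bibitem[Gi01]{gi} {\sc V.~Ginzburg}. The global nilpotent variety is Lagrangian, {\it Duke Math. J.}, {\bf 109} (2001), 511--519.

\bibitem[Gr08]{gr} {\sc W.A.~de Graaf}. Computing with nilpotent orbits in simple Lie algebras of exceptional type, {\it LMS J. Comput. Math.}, {\bf 11} (2008), 280--297.

\bibitem[K63]{ko} {\sc B.~Kostant}. Lie group representations on polynomial rings, {\it Amer. J. Math.}, {\bf 85} (1963), 327--404.

\bibitem[LL26]{ll} {\sc J.C.~Lee} and {\sc S.~Lee}. Symplectic leaves of meromorphic Hitchin systems, arXiv:2606.31123.

\bibitem[MF78]{mf} {\sc A.S.~Mishchenko} and {\sc A.T.~Fomenko}. Euler equations on finite-dimensional Lie groups, {\it Math. USSR-Izv.}, {\bf 12} (1978), 371--389.

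\bibitem[M18]{mo} {\sc A.~Moreau}. A remark on Mishchenko--Fomenko algebras and regular sequences, {\it Selecta Math.}, {\bf 24} (2018), 2651--2657.

\bibitem[O03]{ov} {\sc S.~Ovsienko}. Strongly nilpotent matrices and Gelfand--Zetlin modules, {\it Linear Algebra Appl.}, {\bf 365} (2003), 349--367.

\bibitem[P03]{p03} {\sc D.~Panyushev}. The index of a Lie algebra, the centralizer of a nilpotent element, and the normalizer of the centralizer, {\it Math. Proc. Cambridge Philos. Soc.}, {\bf 134} (2003), 41--59.

\bibitem[PY19]{py} {\sc D.~Panyushev} and {\sc O.~Yakimova}. Poisson-commutative subalgebras and complete integrability on non-regular coadjoint orbits and flag varieties, {\it Math. Z.}, {\bf 295} (2020), 101--127; arXiv:1902.09221. (Statement numbers refer to the arXiv version of February 2019.)

\bibitem[S02]{sh} {\sc V.V.~Shuvalov}. On the limits of Mishchenko--Fomenko subalgebras in Poisson algebras of semisimple Lie algebras, {\it Funct. Anal. Appl.}, {\bf 36} (2002), 298--305.

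\bibitem[Ta02]{ta} {\sc A.A.~Tarasov}. The maximality of certain commutative subalgebras in Poisson algebras of a semisimple Lie algebra, {\it Russian Math. Surveys}, {\bf 57} (2002), 1013--1014.

\bibitem[Th91]{th} {\sc R.C.~Thompson}. Pencils of complex and real symmetric and skew matrices, {\it Linear Algebra Appl.}, {\bf 147} (1991), 323--371.

\bibitem[V91]{vi} {\sc E.B.~Vinberg}. On certain commutative subalgebras of a universal enveloping algebra, {\it Math. USSR-Izv.}, {\bf 36} (1991), 1--22.

\bibitem[Y06]{ya} {\sc O.~Yakimova}. The index of centralizers of elements in classical Lie algebras, {\it Funct. Anal. Appl.}, {\bf 40} (2006), 42--51.

\end{thebibliography}
\end{document}
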